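# Perfect locally finite minimal non-FC groups exist

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime p we construct a perfect transitive p-group of finitary permutations of a countably infinite set, all of whose proper subgroups have only finite orbits. This settles the Belyaev–Sesekin problem on minimal non-FC groups, Hartley's problem on perfect locally finite barely transitive groups, and the existence problem for finitary barely transitive groups.

## 1. Introduction

A group G is *pseudocentral* if the normal closure of the centralizer of each element is G. Brescia, Di Siena, Ingrosso and Trombetti [7] study this property in connection with FC-groups (groups with finite conjugacy classes), CC-groups and minimality problems. They show that hypercentral pseudocentral groups are abelian, while infinitely iterated wreath products give non-abelian pseudocentral p-groups. Asking how small such a p-group can be leads to a much older problem.

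A group is *minimal non-𝔛* if it lacks the property 𝔛 but all its proper subgroups have it. A transitive group on an infinite set is *barely transitive* if its proper subgroups have only finite orbits. A permutation is *finitary* if it has finite support. The Kourovka Notebook [10] records the following questions.

1. Is every locally finite minimal non-FC group distinct from its derived subgroup? (Belyaev and Sesekin, Problem 5.1.)
2. Can a locally finite barely transitive group be perfect? (Hartley.)
3. Do finitary barely transitive groups exist? (Problem 15.22.)

**Previously known results.**

- The non-perfect minimal non-FC groups were classified by Belyaev and Sesekin [3, 6].
- By Belyaev [3] and Kuzucuoğlu–Phillips [11], a perfect locally finite minimal non-FC group must be a p-group.
- Belyaev [4] and Leinen [12] reduced the existence of such a group to finitary permutation groups. Asar [2] proved non-existence under additional hypotheses.
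- Groups of Heineken–Mohamed type give soluble barely transitive groups [8]. A locally finite barely transitive group is not simple [9], is a p-group, and is soluble if its point stabilizer is soluble [5].
- The analogous question for nilpotency has no perfect example among locally nilpotent p-groups [1].

We answer all three questions, for every prime.

**Theorem A.** *For every prime p there is a perfect transitive p-group G of finitary permutations of a countably infinite set such that every proper subgroup of G has only finite orbits.*

**Corollary B.** *The group G is locally finite, perfect and barely transitive. It is minimal non-FC, minimal non-CC, minimal non-hypercentral and minimal non-(residually finite). It is pseudocentral, and all its proper pseudocentral subgroups are abelian.*

**Outline.** We build finite transitive p-groups Pₙ on nested sets Δₙ. Each Pₙ carries p pairs of characters (θ_c, ψ_c). A subgroup H of G with an infinite orbit induces subgroups Hₙ ≤ Pₙ, and it suffices to show that Hₙ = Pₙ. We arrange three things.

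- For some c, every Hₙ contains an element on which ψ_c vanishes and θ_c has nearly maximal order.
- Suppose Hₙ has cyclic image in a specified elementary abelian quotient for all large n. Then the characters θ_c at different levels are compatible on H up to bounded error. As they eventually vanish on each element of G, this contradicts the first property.
- If that image is non-cyclic, H induces the full group at lower levels.

Sections 2–4 construct the passage between levels inside free pro-p groups. Realizing polynomials by power maps (Lemma 2.2) is an idea taken from Malestein and Putman [13]. The affine actions in §3.3 are modelled on the Hantzsche–Wendt group.

## 2. Free pro-p groups

Fix p. Write ℤ_p for the p-adic integers. A *free group* means a finitely generated free pro-p group. Subgroups of pro-p groups are closed, and homomorphisms are continuous. We write Φ for the Frattini subgroup and Φʲ for its iterates. We use three standard facts [14].

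- An open subgroup of a free group E is free, of rank at least that of E.
- Homomorphisms from E lift through epimorphisms of pro-p groups.
- (Gaschütz) If P → A is an epimorphism of finite p-groups and P can be generated by rank(E) elements, every epimorphism E → A lifts to an epimorphism E → P.

An element of E is *primitive* if it lies outside Φ(E). Elements are *independent* if they are linearly independent modulo Φ(E). For K ≤ E put

rk K = rk_E K = dim KΦ(E)/Φ(E).

If R ≤ E is open, the *return* of g to R is the least positive power of g lying in R.

**Lemma 2.1.** *Let R be open in a free group E, and let K ≤ E.*

(a) *If g is primitive or g ∉ R, its return is primitive in R.*

(b) *If rk_E K ≥ 2, then rk_R(K∩R) ≥ 2.*

(c) *If v ∈ K is primitive and rk_R(K∩R) = 1, then K = ⟨v⟩(K∩R).*

*Proof.* First let R have index p. Write R = χ⁻¹(pℤ_p) with χ: E → ℤ_p onto. We have Φ(R) ≤ Φ(E) and χ(Φ(R)) ⊆ p²ℤ_p. So g ∉ R implies gᵖ ∈ Φ(E)∖Φ(R), and (a) follows.

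For (b), choose independent g, h ∈ K with h ∈ R. Then h and the return of g are independent in R.

Part (c) is clear if v ∉ R or K ≤ R. In the remaining case rk_E K ≥ 2, contrary to (b).

In general, connect R to E by steps of index p. In (c), all intermediate ranks equal 1 by (a) and (b). ∎

In particular, the return of a primitive g to Φʲ(E) is g^{pʲ}. Below, a *form* is a homogeneous polynomial over 𝔽_p, regarded as a function.

**Lemma 2.2.** *If q is a form of degree pʲ on E/Φ(E), there is a homomorphism e: Φʲ(E) → 𝔽_p with e(g^{pʲ}) = q(g) for all g ∈ E.*

*Proof.* Let j = 1, and let x, y: E → 𝔽_p be homomorphisms. Lift (x,y) through the epimorphism 𝔽_p ≀ C_p → 𝔽_p² given by the sum of the base coordinates and the projection to C_p. Then Φ(E) maps into the base. Let e be one base coordinate. We get e(gᵖ) = x(g) if y(g) ≠ 0, and e(gᵖ) = 0 otherwise.

This realizes xy^{p−1}. These forms span all forms of degree p by polarization, since (p−1)! is invertible.

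For j > 1, write a monomial of degree pʲ as a product of p monomials of degree p^{j−1}. Realize these by e₁,…,e_p on Φ^{j−1}(E), and apply the case j = 1 to e₁⋯e_p. ∎

Fix r ≥ 1. The *direction modulo pʳ* of a primitive g is the cyclic subgroup [g] generated by its image in E^{ab}/pʳE^{ab}. Choose a primitive representative g_D of each direction D. If [g] = D, then g is congruent to g_D^{t(g)} in this quotient, for some t(g) ∈ ℤ_p^×.

**Lemma 2.3.** *For all sufficiently large ℓ there are homomorphisms e_D: Φ^ℓ(E) → 𝔽_p such that, for every primitive g,*

*e_D(g^{p^ℓ}) = t(g) mod p if [g] = D, and e_D(g^{p^ℓ}) = 0 otherwise.*

*Proof.* We first claim that if g, h have different directions modulo pˢ, with s ≥ 2, then gᵖ, hᵖ have different directions modulo p^{s−1} in Φ(E).

If g, h are independent, take λ: E → ℤ_p² sending them to a basis. Then λ/p shows that gᵖ, hᵖ are independent in Φ(E).

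Otherwise there are λ₁, λ₂: E → ℤ_p such that λ₁(g) and λ₁(h) are units, λ₂(g) = 0, and λ₂(h) ∈ pℤ_p∖pˢℤ_p. On the free group λ₂⁻¹(pℤ_p), lift (λ₂/p, λ₁ mod p) to ℤ_p ≀ C_p as in Lemma 2.2. A base coordinate gives δ: Φ(E) → ℤ_p with δ(gᵖ) = 0 and δ(hᵖ) = λ₂(h)/p ∉ p^{s−1}ℤ_p. This proves the claim.

Let V be the Frattini quotient of Φ^{r−1}(E). Let S_D ⊆ V∖{0} consist of the classes of g^{p^{r−1}} with [g] = D. These sets are invariant under 𝔽_p^×, and they are disjoint by the claim.

Choose λ_D: E → ℤ_p with λ_D(g_D) = 1. Multiply the linear form on V induced by p^{1−r}λ_D by the indicator function of S_D. The resulting function q satisfies q(tx) = tq(x) for all t ∈ 𝔽_p. Every monomial in its reduced polynomial therefore has positive degree congruent to 1 modulo p−1. Raising positive exponents by multiples of p−1 expresses q as a form of degree pʲ, for any large j. Now apply Lemma 2.2 to Φ^{r−1}(E). ∎

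## 3. Reductions

The index c ranges over {0,…,p−1}. A *marked group* is a free group E with a homomorphism

π = (θ_c, ψ_c)_c : E → ℤ_p^{2p}.

An element v has *type (c,b)* if it is primitive, θ_c(v) ∉ p²ℤ_p and ψ_c(v) ∈ pᵇℤ_p.

Let (E,π) and (E\*,π\*) be marked groups. Consider an open subgroup R ≤ E, a homomorphism f: R → E\*, and an integer k ≥ 0 called the *cost*. Write g\* for the image under f of the return of g to R. For K ≤ E write K\* = f(K∩R).

We call (R,f,k) a *reduction* E ⇝ E\* if the following hold for all c and all b ≥ k.

- **(R1)** If g is primitive or g ∉ R, then g\* is primitive.
- **(R2)** If rk K ≥ 2, then rk K\* ≥ 2.
- **(R3)** If v has type (c,b), then v\* has type (c,b−k).
- **(R4)** Suppose K contains an element of type (c,b), rk K\* = 1, and ψ_c\*(K\*) ⊆ p^{b−k}ℤ_p. Then ψ_c(K) ⊆ pᵇℤ_p, and θ_c(x) ≡ pᵏθ_c\*(f(x)) mod pᵇ for all x ∈ K∩R.

The composite of two reductions is (f₁⁻¹(R₂), f₂f₁, k₁+k₂), and it is again a reduction. Indeed, the operations g ↦ g\* and K ↦ K\* compose, which gives (R1)–(R3). For (R4), the intermediate subgroup has rank 1 by (R1) and (R2), and it contains an element of type (c,b−k₁) by (R3). Apply (R4) to the second reduction and then to the first.

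We need three kinds of reduction.

### 3.1 Restrictions

Let R be Φᵏ(E) or π⁻¹(pᵏℤ_p^{2p}). Put E\* = R, f = id and π\* = p^{−k}π.

This is a reduction of cost k. Lemma 2.1 gives (R1) and (R2). Property (R3) holds because v\* = v^{pʲ} with j ≤ k. In (R4), Lemma 2.1(c) gives K = ⟨v⟩(K∩R), where v has type (c,b), and both conclusions follow.

### 3.2 Power reductions

Let U and U\* be finite 𝔽_p-spaces. Call q: U → U\* *spreading* if

- its coordinates are forms of degree p;
- q(x) ≠ 0 for x ≠ 0;
- its values on each plane span a space of dimension at least 2.

A map given by forms of degree p satisfies q(tx) = tq(x). So it is spreading whenever it is injective. This applies to the identity, whose coordinates are the forms xᵢᵖ.

A direct sum of spreading maps is spreading. Indeed, suppose the values of q₁⊕q₂ on a plane are multiples of (a₁,a₂), say with a₁ ≠ 0. Then the plane projects injectively to the first summand, and q₁ has collinear values on its image, a contradiction.

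**Lemma 3.1.** *If the finite field 𝔽_Q contains 𝔽_{pᵖ}, the norm Nm: 𝔽_{Qᵖ} → 𝔽_Q is spreading.*

*Proof.* Only the condition on planes needs proof. Suppose it fails. After scaling, the plane is spanned by 1 and some t ∉ 𝔽_p, and Nm(a+t) ∈ 𝔽_p for all a ∈ 𝔽_p. By interpolation, the monic polynomial m(X) = ∏_{i<p}(X+t^{Qⁱ}) lies in 𝔽_p[X].

If t ∈ 𝔽_Q, then m = Xᵖ+tᵖ, forcing t ∈ 𝔽_p. Otherwise m is irreducible over 𝔽_Q, hence over 𝔽_p, so its roots lie in 𝔽_{pᵖ} ⊆ 𝔽_Q. Both cases are contradictory. ∎

Let E(U) be the free group of rank 2p + dim U, equipped with an epimorphism (π,η): E(U) → ℤ_p^{2p} × U. This induces an isomorphism on Frattini quotients.

Now let E be marked, and let η: E → U be a homomorphism such that (π mod p, η) is injective on E/Φ(E). Let q: U → U\* be spreading. Lemma 2.2 gives e: Φ(E) → U\* with e(gᵖ) = q(η(g)). Lift (π/p, e) to f: Φ(E) → E(U\*). Then

(π\*,η\*)(f(gᵖ)) = (π(g), q(η(g))) for all g ∈ E.  (1)

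This is a reduction of cost 1. Properties (R1) and (R2) hold because id⊕q is spreading, and (R3) follows from (1). In (R4) we have rk K = 1 by (R2). So K = ⟨v⟩(K∩Φ(E)), and the conclusions follow from π = pπ\*f on Φ(E).

If q is onto, (1) shows that f is onto.

### 3.3 Twists

Fix a *precision* r ≥ 2 and use directions modulo pʳ. Having type (c,r) depends only on the direction. Take ℓ ≥ r as in Lemma 2.3, and put k = ℓ+1 and E₁ = Φᵏ(E).

Let ζ be a primitive p-th root of unity and 𝒪 = ℤ_p[ζ]. There is an epimorphism

𝒪 ⋊ ⟨ζ⟩ → 𝔽_p², (z,ζⁱ) ↦ (z mod (1−ζ), i).

For each direction D, lift (e_D, Σ_{D′≠D} e_{D′}) through it to a homomorphism φ_D on Φ^ℓ(E). Then φ_D(E₁) ⊆ 𝒪. Choose a ℤ_p-linear map τ: 𝒪 → ℤ_p lifting reduction modulo 1−ζ, and put

μ_D = p⁻¹τφ_D : E₁ → ℚ_p.

Let g be primitive, and put w = g^{p^ℓ} and y = wᵖ. If [g] = D, then φ_D(w) is a translation, and

μ_D(y) ∈ t(g) + pℤ_p.  (2)

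If [g] ≠ D, then φ_D(w) is a non-trivial rotation. Since 1+ζ+⋯+ζ^{p−1} = 0,

μ_D(y) = 0, and Σ_{i=0}^{p−1} μ_D(x^{wⁱ}) = 0 for all x ∈ E₁.  (3)

Choose ε ∈ ℤ_p and coefficients a_{c,D} ∈ ℚ_p subject to the following condition.

**(T)** If g_D has type (c,r), then a_{c,D} = 0, and a_{j,D} ∈ −ψ_j(g_D) + pℤ_p for all j.

Define homomorphisms E₁ → ℚ_p by

σ_c = Σ_D a_{c,D} μ_D,  θ_c\* = p^{−k}θ_c + εσ_c,  ψ_c\* = (p^{−k}ψ_c + σ_c)/p.

Let E\* = R be the open subgroup of E₁ on which π\* takes values in ℤ_p^{2p}, and let f = id. For primitive g, with D = [g], y = g^{pᵏ} and μ = μ_D(y), we have

θ_c\*(y) = θ_c(g) + εa_{c,D}μ,  ψ_c\*(y) = (ψ_c(g) + a_{c,D}μ)/p.  (4)

**Lemma 3.2.** *This is a reduction of cost k. For s ≥ r, it takes elements of type (c,s) to elements of type (c,s−1).*

*Proof.* Lemma 2.1 gives (R1) and (R2).

Let v have type (c,s) with s ≥ r. By (T), (2) and (4), π\*(v^{pᵏ}) is integral, so v\* = v^{pᵏ}. Also θ_c\*(v\*) = θ_c(v) and ψ_c\*(v\*) = ψ_c(v)/p. This proves the second assertion. As k ≥ r, it also proves (R3).

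For (R4), let v ∈ K have type (c,b). Lemma 2.1(c) gives K = ⟨v⟩(K∩R). Since v^{pᵏ} ∈ R, we get K∩R = K∩E₁, which is normal in K.

Put w = v^{p^ℓ} and let x ∈ K∩R. Because a_{c,[v]} = 0, formula (3) gives

p^{−k}ψ_c(x) = Σ_{i=0}^{p−1} ψ_c\*(x^{wⁱ}) ∈ p^{b−k}ℤ_p.

Hence ψ_c(K) ⊆ pᵇℤ_p. Moreover σ_c(x) = pψ_c\*(x) − p^{−k}ψ_c(x) lies in p^{b−k}ℤ_p, which gives the congruence for θ_c. ∎

## 4. The main reduction

Put Γ = E(𝔽_{pᵖ}), a free group of rank 3p.

**Proposition 4.1.** *Let b ≥ 2 and d ≥ 1. There are reductions Γ ⇝ M ⇝ Γ, with M of rank at least d, such that:*

(i) *the first takes every K ≤ Γ with rk K ≥ 2 onto M, and the homomorphism of the second is onto;*

(ii) *their composite takes each primitive element to an element of type (c,b) for some c;*

(iii) *the open subgroup of the composite lies in Φ⁵(Γ).*

*Proof.* We compose a sequence of reductions. Throughout, E denotes the current marked group. We follow the images of the primitive elements of Γ, and the images K of the subgroups of Γ with rk ≥ 2. Put r = p(b+1)+1.

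**Step 1: controlling θ.** Apply a twist with precision 2r and ε = 1. If g_D has type (c,2r) for some c, take each a_{j,D} to be the element of {0,…,p−1} congruent to −ψ_j(g_D) modulo p. For all other D, take every a_{j,D} = 1/p. Condition (T) holds.

For g in a direction of the second kind, (4) shows that every θ_j\*(y) has valuation −1 and every ψ_j\*(y) has valuation −2. Thus g\* = y^{p²}. Each primitive element of Γ has therefore become an element satisfying one of the following:

- (α) it has type (c,2r−1) for some c;
- (β) none of its θ-coordinates lies in p²ℤ_p.

This step also ensures (iii).

**Step 2: making some ψ small.** Apply r−1 twists, each with precision r and ε = p². In each, take a_{c,D} = 0 if g_D has type (c,r). Choose the other coefficients so that, for all c and D,

a_{c,D} ≡ −(1+cp)ψ_c(g_D) mod pʳ.  (5)

Condition (T) holds. We impose one more requirement.

(∗) If D₀,…,D_{p−1} are distinct and, for each c, g_{D_c} is not of type (c,r), then det(a_{j,D_c}) ≠ 0.

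Each such determinant is a non-zero polynomial in the coefficients not prescribed to be zero, since it contains the monomial ∏_c a_{c,D_c}. There are finitely many determinants, and each variable ranges over an infinite set. So (∗) can be arranged.

Let g be primitive, and put u = μ/t(g) ∈ 1+pℤ_p. By (4) and (5), g\* = y and

θ_c\*(g\*) ≡ θ_c(g) mod p²,

ψ_c\*(g\*) ≡ ψ_c(g)·((1−u)/p − cu) mod p^{r−1}.

The p factors (1−u)/p − cu are integral and run through all residues modulo p. One of them is divisible by p, so

∏_c ψ_c\*(g\*) ∈ p·(∏_c ψ_c(g))ℤ_p + p^{r−1}ℤ_p.

After r−1 twists, the product lies in p^{p(b+1)}ℤ_p. So some ψ_c lies in p^{b+1}ℤ_p, and an element satisfying (β) has acquired type (c,b+1). An element satisfying (α) now has type (c,r), by Lemma 3.2. Thus every primitive element of Γ has become an element of type (c,b+1) for some c.

**Step 3: making π onto.** We first show that each of our subgroups K now satisfies

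ℚ_p·π(K) = ℚ_p^{2p}.  (6)

Write vectors as (θ,ψ) with θ, ψ ∈ ℚ_pᵖ. Put

T(θ,ψ) = (θ, ψ/p),  Λ = {(p²a, a/p) : a ∈ ℚ_pᵖ}.

Consider one twist from Step 2. Let g ∈ K be primitive, with direction D. As rk K ≥ 2, there is a primitive h ∈ K with a different direction. Put y = g^{pᵏ}, w = h^{p^ℓ} and z = ∏_{i<p} y^{wⁱ}.

By the second part of (3), μ_D(z) = 0. For D′ ≠ D, the first part of (3) shows that μ_{D′} vanishes on every conjugate of y. Writing a_D = (a_{c,D})_c, we obtain

π\*(z) = pTπ(g),  π\*(y) = Tπ(g) + μ·(p²a_D, a_D/p).

Both vectors lie in ℚ_p·π\*(K\*), because K∩R has finite index in K∩E₁.

For each c, there are independent x, x′ ∈ K with θ_c(x) = 0. The elements x(x′)^{p²i}, for 0 ≤ i < p, have p distinct directions, and none has type (c,r). So K contains elements with directions D₀,…,D_{p−1} as in (∗). Since K is generated by its primitive elements, it follows that

ℚ_p·π\*(K\*) ⊇ T(ℚ_p·π(K)) + Λ.

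As TΛ + Λ = ℚ_p^{2p}, two twists give (6).

Next, there is a single s such that π(K) ⊇ pˢℤ_p^{2p} for all our K. All homomorphisms f used so far are identities, so E is open in Γ. For each independent pair g, h ∈ Γ, (6) provides 2p ordinary words in g, h which lie in E and whose π-values have non-zero determinant. On a neighbourhood of the pair, these words remain in E and the determinant has the same valuation. The set of independent pairs is compact, so s exists.

Apply the restriction to π⁻¹(pˢℤ_p^{2p}). Now π(K) = ℤ_p^{2p} for all our K. An element v of type (c,b+1) satisfies π\*(v\*) = p^{−i}π(v) with i ∈ {0,1}, since θ_c\*(v\*) is integral. So v\* has type (c,b).

Every remaining reduction satisfies π\*(g\*) = π(g) for primitive g. This gives (ii).

**Step 4: additional coordinates.** Choose j ≥ 3 with pʲ ≥ d, and put m = pʲ−p. Then m > p. Let n be the rank of the current group E.

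For large s, colour the directions modulo pˢ with the m+1 vectors consisting of 0 and the standard basis of 𝔽_pᵐ. We require that, for every independent pair g, h, the p^{s−1} distinct directions [gh^{pi}], 0 ≤ i < p^{s−1}, receive all colours. A uniformly random colouring fails with probability at most

p^{2sn}(m+1)(m/(m+1))^{p^{s−1}}.

This is less than 1 for large s, so such a colouring exists.

Apply Lemma 2.3 to these directions and put γ = Σ_D e_D·colour(D): Φ^ℓ(E) → 𝔽_pᵐ. Apply the restriction to Φ^ℓ(E).

For independent g, h ∈ K, the elements (gh^{pi})\* all have the same value of π\* modulo p. Their γ-values include zero and a non-zero multiple of each basis vector. Also π\*(K\*) = ℤ_p^{2p}, as is seen from p^ℓ-th powers. So, for each of our subgroups,

(π mod p, γ): K → 𝔽_p^{2p} ⊕ 𝔽_pᵐ is onto.  (7)

**Step 5: reaching M.** Embed the current Frattini quotient in a field of order p^{pⁱ} with i ≥ 2. Together with γ, this gives a map η as required in §3.2. Apply power reductions with q = Nm⊕id until we reach E(U), where U = 𝔽_{pᵖ} ⊕ 𝔽_pᵐ. By (1), property (7) persists, with γ now the second component of η.

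Identify 𝔽_{pᵖ} additively with 𝔽_pᵖ. Apply one more power reduction, using the bijection

q(x,z) = (x + κ(z), z), where κ(z) = z_m^{p−1}(z₁,…,z_p).

Let M = E(U) be its target.

Suppose K\* ≠ M. Write η(g) = (x(g),z(g)). By (1), there are linear forms λ, λ′, λ″, not all zero, such that

λ(π(g) mod p) + λ′(x(g) + κ(z(g))) + λ″(z(g)) = 0 for all g ∈ K.

Since z maps K onto 𝔽_pᵐ, the function λ′κ is additive. It vanishes on the standard basis, so it is zero. As κ is onto, λ′ = 0. Now (7) gives λ = λ″ = 0, a contradiction. Thus K\* = M.

**Step 6: returning to Γ.** Since dim U = pʲ, identify U with the field of order p^{pʲ}. Apply power reductions given by norms until the field is 𝔽_{pᵖ}. Norms are onto, so the resulting reduction M ⇝ Γ has a surjective homomorphism. This completes (i). ∎

## 5. The permutation groups

For b ≥ 2 put A_b = (ℤ/pᵇ)^{2p} × 𝔽_{pᵖ}. Let ω_b: Γ → A_b be induced by (π,η). Whether g is primitive, whether it has type (c,b), and the value of rk K can all be read from images under ω_b. We use the same terms for those images.

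A *level* consists of a finite transitive p-group P on a set Δ and an epimorphism ρ: P → A_b. Through ρ we speak of primitive elements, types and rk in P. If Δ is a block for a permutation group H, write H^Δ for the group induced on Δ by its setwise stabilizer.

Suppose we are given a level and the following data:

- a normal subgroup N of P contained in ker ρ;
- a reduction (R,f,k): Γ ⇝ Γ;
- a homomorphism f̃: R → P with ρf̃ = ω_b f and f̃(R)N = P.

Let Δ⁺ = Γ ×_R Δ be the induced Γ-set, with action ι: Γ → Sym(Δ⁺). It is a disjoint union of |Γ:R| translates of Δ. Extend N by the identity outside Δ. Let B be the direct product of its conjugates on these translates, and put

P⁺ = ι(Γ)B.

This is a finite transitive p-group, B is normal in it, Δ is a block, and (P⁺)^Δ = P.

**Lemma 5.1.** *The formula ρ⁺(ι(g)x) = ω_{b+k}(g), for g ∈ Γ and x ∈ B, defines an epimorphism P⁺ → A_{b+k}. If H ≤ P⁺ and K = ι⁻¹(HB), then*

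ω_{b+k}(K) = ρ⁺(H),  f̃(K∩R)N = H^Δ N,  ω_b(K\*) = ρ(H^Δ).  (8)

*Proof.* We must show that ω_{b+k} kills the normal subgroup K₀ = ι⁻¹(B). We have K₀ ≤ R and ω_b f(K₀) = 0. By (R1), K₀ contains no primitive element, so η(K₀) = 0.

Fix c. Choose v ∈ Γ with θ_c(v) = 1 and ψ_c(v) = 0, and put J = ⟨v⟩K₀. Then ω_b(J\*) is generated by ω_b(v\*). By (R3), v\* has type (c,b). Hence rk J\* = 1 and ψ_c(J\*) ⊆ pᵇℤ_p. Applying (R4) with b+k in place of b shows that ψ_c and θ_c vanish modulo p^{b+k} on K₀. So ρ⁺ is well defined.

Finally, HB = ι(K)B, and the stabilizer of Δ in this group is ι(K∩R)B. This gives (8). ∎

We now construct levels (Pₙ, Δₙ, ρₙ: Pₙ → A_{bₙ}), writing Wₙ = ker ρₙ. Start with P₀ = A₂ acting regularly, and fix a point o ∈ Δ₀. Put P_{n+1} = Pₙ⁺, using the following data.

**For n even,** take N = Wₙ and the power reduction Γ ⇝ Γ with q = id. Its homomorphism f is onto, so any lift f̃ of ω_{bₙ}f will do. Here Δ_{n+1} consists of p^{3p} translates of Δₙ.

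**For n odd,** take N = Pₙ′ and the composite reduction of Proposition 4.1, with b = bₙ and d = |Pₙ|. Write its two factors as (R₁,f₁,k₁) and (R₂,f₂,k₂). The free group R₂ has rank at least d. By Gaschütz's lemma, ω_{bₙ}f₂ lifts to an epimorphism R₂ → Pₙ. Let f̃ be its composite with f₁.

In the odd case, Proposition 4.1(i) gives f̃(K∩R) = Pₙ whenever rk K ≥ 2, in particular for K = Γ. Since Pₙ′ ≤ Φ(Pₙ), formula (8) yields:

If n is odd, H ≤ P_{n+1} and rk H ≥ 2, then H^{Δₙ} = Pₙ.  (9)

The integers bₙ increase strictly. Put Ω = ⋃Δₙ, and extend all permutations of Δₙ to Ω by the identity.

**Lemma 5.2.** *We have W₀′ ≤ P₁″ ≤ W₂′ ≤ P₃″ ≤ ⋯. If L is the union of this chain, the orbit of o under L″ is infinite.*

*Proof.* For odd n we have Pₙ′ = N ≤ W_{n+1}, so Pₙ″ ≤ W_{n+1}′.

Let n be even and w ∈ Wₙ. For any other translate Δ′ of Δₙ in Δ_{n+1}, choose t ∈ P_{n+1} taking Δₙ to Δ′. The commutator w·tw⁻¹t⁻¹ lies in P_{n+1}′, agrees with w on Δₙ, and is supported in Δₙ∪Δ′. Do this for w₁, w₂ ∈ Wₙ, using two different translates. The commutator of the resulting elements is [w₁,w₂]. Hence Wₙ′ ≤ P_{n+1}″.

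For odd n we have ι(Γ′) ≤ W_{n+1}, so ι(Γ⁽⁴⁾) ≤ L″. The group Γ maps onto the fivefold iterated wreath product of C_p, which has derived length 5 and trivial fifth Frattini subgroup. Thus Γ⁽⁴⁾ is not contained in Φ⁵(Γ). By Proposition 4.1(iii), some element of L″ moves o outside Δₙ. ∎

So L is a locally finite p-group of finitary permutations. Every Δₙ is a block for L, and L^{Δₙ} ≤ Pₙ. Each element of L belongs to Wₙ for all large n.

## 6. Proof of the main results

**Proposition 6.1.** *If H ≤ L and the H-orbit of o is infinite, then H is transitive and contains L′.*

*Proof.* Put Hₙ = H^{Δₙ}, so that Hₙ = (H_{n+1})^{Δₙ}. Let Kₙ ≤ Γ be the subgroup associated with H_{n+1} in Lemma 5.1. By (8), Kₙ has the same image as H_{n+1} in A_{b_{n+1}}, and Kₙ\* has the same image as Hₙ in A_{bₙ}.

*Claim 1. There is c such that every Hₙ contains an element of type (c,bₙ).*

For infinitely many n, an element of H takes o into Δ_{n+1}∖Δₙ. It stabilizes Δ_{n+1} but not Δₙ, so Kₙ is not contained in R. By (R1), Hₙ contains a primitive element. Using (R1) to descend, this holds for every n.

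Proposition 4.1(ii) now gives, for each odd n, an element of type (c,bₙ) in Hₙ for some c. One value of c occurs infinitely often, and (R3) carries it to all lower levels.

*Claim 2. We have rk Hₙ ≥ 2 for every n.*

Otherwise, by (R2) and Claim 1, there is s such that rk Hₙ = 1 for all n ≥ s. For n ≥ s put βₙ = bₙ − b_s.

We show by induction that ψ_c vanishes modulo p^{βₙ} on ρₙ(Hₙ). This is vacuous for n = s. The reduction between levels n+1 and n has cost β_{n+1} − βₙ. By Claim 1, Kₙ contains an element of type (c,β_{n+1}). So (R4), with b = β_{n+1}, gives the inductive step.

For x ∈ H stabilizing Δₙ, let ϑₙ(x) be the θ_c-coordinate of ρₙ(x|Δₙ). The same application of (R4) gives

ϑ_{n+1}(x) ≡ p^{β_{n+1}−βₙ} ϑₙ(x) mod p^{β_{n+1}}.

But x ∈ W_m for large m, so ϑ_m(x) = 0. Descending from m gives ϑₙ(x) ≡ 0 mod p^{βₙ}. Once βₙ ≥ 2, this contradicts Claim 1. Claim 2 follows.

By (9), Hₙ = Pₙ for all odd n. In particular H is transitive.

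Let x, y ∈ L, and choose an odd n with x, y ∈ Pₙ″. There is h ∈ H agreeing with x on Δₙ. Choose an odd m > n such that Δ_m contains the support of h. There is h′ ∈ H agreeing with y on Δ_m. Then

[h,h′] = [h,y] = [x,y].

Hence L′ ≤ H. ∎

**Proof of Theorem A.** Put G = L′. By Lemma 5.2, Proposition 6.1 applies to L″. So G = L″ is perfect and transitive. If H ≤ G has an infinite orbit, then o lies in an infinite orbit of some G-conjugate of H. That conjugate equals G by Proposition 6.1, so H = G. ∎

**Proof of Corollary B.** A proper subgroup H is finitary and has finite orbits. It therefore embeds in the restricted direct product of the finite p-groups it induces on its orbits. So H is an FC-group, a CC-group, hypercentral and residually finite.

Every finite subset of Ω lies in a finite block. Hence G can move any finite set off any other. Every non-trivial element therefore has infinitely many conjugates. So G is not an FC-group, has trivial centre, and is not hypercentral.

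Finite and Černikov p-groups are soluble, so the perfect group G has no non-trivial quotient of either kind. Thus G is not residually finite. If it were a CC-group, each quotient G/C_G(x^G) would be Černikov, hence trivial, contrary to Z(G) = 1.

Finally, let x, y ∈ G. Some conjugate of y has support disjoint from that of x, and so centralizes x. Hence C_G(x)^G = G, and G is pseudocentral. A proper pseudocentral subgroup is hypercentral, and hypercentral pseudocentral groups are abelian [7, Chapter 2]. ∎
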